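\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathcal E}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{The minimal growth of Fatou--Bieberbach maps of $\C^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how slowly an injective entire map of $\C^n$, $n\geq2$, can grow without being surjective. For $\psi$ nondecreasing, there is such a map with $\log M(r)\leq\psi(r)\log r$ for large $r$ if and only if $\int^\infty\psi(r)^{1-n}\,dr/r$ converges. This extends the surjectivity of injective polynomial maps to the largest possible growth classes. We also prove that the same integral gives the exact growth condition for the Casorati--Weierstrass theorem for nondegenerate entire maps of $\C^n$.
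\end{abstract}

\section{Introduction}

We consider entire maps $f:\C^n\to\C^n$ with $n\geq2$, and we measure their growth by the maximum modulus $M(r,f)=\max_{\|z\|\leq r}\|f(z)\|$. The map $f$ is \emph{nondegenerate} if its Jacobian determinant does not vanish identically, and it has the \emph{Casorati--Weierstrass property} if its image is dense. A \emph{Fatou--Bieberbach map} is an entire map which is injective but not surjective. The classical examples parametrize the basin of an attracting fixed point of an automorphism, and their images can omit open sets (see \cite{RR}).

Polynomial maps show neither pathology. A nondegenerate polynomial map has dense image, and an injective one is surjective \cite{BR,Ax}. Finite order is not enough for either conclusion, since the classical examples have finite order (see \cite{SW}). It is therefore natural to ask at which rate of growth the two statements break down.

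For the first statement this question has a long history in value distribution theory. Criteria for a dense image were given by Chern \cite{Chern}, Stoll \cite{Stoll}, Wu \cite{Wu}, and Carlson and Griffiths \cite{CG}. Sibony and Wong \cite{SW} obtained sufficient conditions in which $\log M(r,f)$ is bounded by a power of $\log r$. More recently, de Th\'elin \cite{dT} and Burns and Sibony \cite{BS} derived criteria of this kind from the construction of limit currents, and \cite{BS} also contains results in which the exceptional values form a pluripolar set. These are all sufficient conditions. As far as we know, no necessary and sufficient growth condition was known for either statement.

In this paper we show that both statements break down at the same place, and we locate it exactly. Given a nondecreasing function $\psi:[e,\infty)\to[1,\infty)$, let $\EE_\psi$ be the class of entire maps $f:\C^n\to\C^n$ such that
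$$
\log M(r,f)\leq\psi(r)\log r\qquad\text{for all sufficiently large } r.
$$
Thus $\psi(r)$ plays the role of the degree of $f$ at scale $r$. The quantity which matters is
$$
I_n(\psi):=\int_e^\infty\frac{dr}{r\,\psi(r)^{n-1}}.
$$

We begin with a preliminary result on omitted values. It is close in statement and in method to the criteria in \cite{SW,dT,BS}, and we include a short proof of the precise form that we need.

\begin{prop}[Omitted values]\label{prop:omitted intro}
If $I_n(\psi)=\infty$ and $f\in\EE_\psi$ is nondegenerate, then $\C^n\setminus f(\C^n)$ is pluripolar.
\end{prop}

Our main result is that an injective map in such a class omits no value at all, and that the condition on $\psi$ cannot be weakened.

\begin{thm}[Minimal growth of Fatou--Bieberbach maps]\label{thm:main}
Let $n\geq2$ and let $\psi:[e,\infty)\to[1,\infty)$ be nondecreasing.
\begin{enumerate}
\item If $I_n(\psi)=\infty$, then every injective map in $\EE_\psi$ is an automorphism of $\C^n$.
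\item If $I_n(\psi)<\infty$, then $\EE_\psi$ contains an injective map with Jacobian determinant $1$ whose image omits a nonempty open set.
\end{enumerate}
In particular, every nondegenerate map in $\EE_\psi$ has the Casorati--Weierstrass property if and only if $I_n(\psi)=\infty$.
\end{thm}

The last sentence follows from part 2 and Proposition~\ref{prop:omitted intro}. No regularity of $\psi$ is required beyond monotonicity. To illustrate the theorem, an injective entire map with
$$
\log M(r,f)=O\left((\log r)^{\frac n{n-1}}(\log\log r)^{\frac1{n-1}}\right)
$$
is an automorphism, whereas for every $\epsilon>0$ there is a Fatou--Bieberbach map with
$$
\log M(r,f)=O\left((\log r)^{\frac n{n-1}}(\log\log r)^{\frac1{n-1}+\epsilon}\right).
$$
As soon as $\psi$ is unbounded, $\EE_\psi$ contains transcendental automorphisms, for instance shears, so part 1 is not a statement about polynomials in disguise.

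The difficulty in part 1 is to remove the pluripolar set left by Proposition~\ref{prop:omitted intro}. The proof in the polynomial case relies on the complement of the image being algebraic, and no such structure is available here. We use instead a length--area estimate in the spirit of Ahlfors and of \cite{dT}, and we iterate it by means of the vanishing of the compactly supported cohomology of $f(\C^n)$. The maps in part 2 are limits of compositions of rescaled copies of one quadratic automorphism, which is regular in the sense of Sibony \cite{Sibony}. Compositions of this kind were studied by Forn\ae ss \cite{Fornaess}, and for $n=2$ our limit maps are those which Boc Thaler \cite{BocThaler} associates with a summable sequence of quadratic shears. What we add is the growth estimate, and a condition for omitting an open set which matches $I_n(\psi)$ exactly.

We close with a comparison with one variable. There, injective entire functions are affine, and every nonconstant entire function of order less than $1$ is surjective. In several variables, by contrast, an injective map of order zero can omit an open set, and the critical exponent $n/(n-1)$ approaches the exponent $1$ of polynomial maps as the dimension increases.

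\subsection*{Notation}
We write $\|\cdot\|$ for the Euclidean norm and $|\cdot|$ for the maximum norm on $\C^n$. We set
$$
\rho(z)=\tfrac12\log(1+\|z\|^2),\qquad \omega=dd^c\rho,
$$
with $d^c$ normalized so that $\int_{\C^n}\omega^n=1$. Note that $\log^+\|z\|\leq\rho(z)\leq\log^+\|z\|+1$. Given $\psi$, we put $\delta(t)=\psi(e^t)$ for $t\geq1$, so that $I_n(\psi)=\int_1^\infty\delta(t)^{1-n}dt$. Products of currents with locally bounded potentials are taken in the sense of Bedford and Taylor. The letter $C$ denotes positive constants which may change from line to line.

\section{Omitted values of maps of slow growth}\label{sect:omitted}

In this section we establish Proposition~\ref{prop:omitted intro}. We start with two standard lemmas, which are also used in Section~\ref{sect:surjective}. The first is a form of the Chern--Levine--Nirenberg inequality.

\begin{lem}\label{lem:degree}
Let $t,A>0$ and $0\leq k\leq n$. Let $u_1,\dots,u_k$ be plurisubharmonic on $\C^n$, with $0\leq u_j\leq A$ on $\{\rho\leq3t\}$. Then
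$$
\int_{\{\rho<t\}}dd^cu_1\wedge\dots\wedge dd^cu_k\wedge\omega^{n-k}\leq(A/t)^k.
$$
\end{lem}

\begin{proof}
Let $\ell=(A/t)(\rho-t)$. We have $\ell<u_j$ on $\{\rho<t\}$ and $\ell>u_j$ on $\{2t<\rho\leq3t\}$. Hence the function $\tilde u_j$ which equals $\max(u_j,\ell)$ on $\{\rho<3t\}$ and $\ell$ on $\{\rho>2t\}$ is plurisubharmonic and locally bounded on $\C^n$, and it agrees with $u_j$ on $\{\rho<t\}$. Since $\tilde u_j-\ell$ has compact support, Stokes' theorem applied to one factor at a time gives
$$
\int_{\C^n}dd^c\tilde u_1\wedge\dots\wedge dd^c\tilde u_k\wedge\omega^{n-k}=\int_{\C^n}(dd^c\ell)^k\wedge\omega^{n-k}=(A/t)^k.\qedhere
$$
\end{proof}

\begin{lem}\label{lem:jensen}
Let $S$ be a closed positive current of bidegree $(n-1,n-1)$ on $\C^n$, and let $g$ be a smooth function with compact support in $(0,\infty)$. Then
$$
\int g(\rho)\,d\rho\wedge d^c\rho\wedge S=\int_0^\infty g(t)\left(\int_{\{\rho<t\}}\omega\wedge S\right)dt.
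$$
\end{lem}

\begin{proof}
Let $G(s)=\int_s^\infty g$. Stokes' theorem applied to the compactly supported current $G(\rho)\,d^c\rho\wedge S$ shows that the left hand side equals $\int G(\rho)\,\omega\wedge S$. Now use Fubini's theorem.
\end{proof}

We recall the facts from pluripotential theory that we need (see \cite{BT}, \cite[Chapters 3--5]{Klimek} and \cite[Chapter III]{Demailly}).
\begin{itemize}
\item A Borel set which is not pluripolar contains a compact set $K$ which is not pluripolar. The regularized extremal function $V\geq0$ of such a $K$ is plurisubharmonic, $V-\rho$ is bounded on $\C^n$, and $(dd^cV)^n=0$ on $\C^n\setminus K$.
\item The Monge--Amp\`ere measure of a locally bounded plurisubharmonic function puts no mass on pluripolar sets.
\item If plurisubharmonic functions $v_j$ decrease to a locally bounded function $v$ and $S$ is a closed positive current, then $dd^cv_j\wedge S\to dd^cv\wedge S$ and $v_j\,dd^cv_j\wedge S\to v\,dd^cv\wedge S$ weakly.
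\end{itemize}

\begin{proof}[Proof of Proposition~\ref{prop:omitted intro}]
The set $f(\C^n)$ is $\sigma$-compact, so its complement is a Borel set. Suppose for a contradiction that the complement contains a compact set $K$ which is not pluripolar. Let $V$ be as above and set
$$
u=\rho\circ f,\qquad v=V\circ f,\qquad S=\sum_{j=0}^{n-1}(dd^cu)^j\wedge(dd^cv)^{n-1-j}.
$$
Since $f$ omits $K$, the measure $(dd^cv)^n$ vanishes wherever $f$ is locally biholomorphic. The critical set of $f$ is pluripolar, so $(dd^cv)^n=0$ on $\C^n$. Choose constants $c$ and $L$ such that $\phi:=v-u-c$ satisfies $-L\leq\phi\leq-1$. Then
\begin{equation}\label{eq:super}
dd^c\phi\wedge S=(dd^cv)^n-(dd^cu)^n=-f^*\omega^n.
\end{equation}

Let $\chi$ be a real smooth function with compact support. For every real smooth function $\tilde\phi$, integration by parts gives
$$
\int\chi^2\tilde\phi\,dd^c\tilde\phi\wedge S
=\int\tilde\phi^2\,d\chi\wedge d^c\chi\wedge S-\int d(\chi\tilde\phi)\wedge d^c(\chi\tilde\phi)\wedge S
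\leq\int\tilde\phi^2\,d\chi\wedge d^c\chi\wedge S.
$$
We apply this to $\tilde\phi=v_j-u-c$, where the $v_j$ are smooth plurisubharmonic functions decreasing to $v$, and we let $j\to\infty$. By \eqref{eq:super} we obtain
\begin{equation}\label{eq:cacc}
\int\chi^2f^*\omega^n\leq\int\chi^2|\phi|\,f^*\omega^n\leq L^2\int d\chi\wedge d^c\chi\wedge S.
\end{equation}

For $t$ large, on $\{\rho\leq3t\}$ we have $0\leq u,v\leq3t\,\delta(3t)+C\leq4t\,\delta(3t)$. Lemma~\ref{lem:degree} then gives
$$
\int_{\{\rho<t\}}\omega\wedge S\leq m(t):=n\,\bigl(4\delta(3t)\bigr)^{n-1},
$$
and $\int^\infty dt/m(t)=\infty$ by hypothesis. Fix $a$ large and $b>a$. Let $g\geq0$ be smooth, supported in $(a,b)$, with $\int g=1$, and let $\chi=\int_\rho^\infty g$. Then $\chi=1$ on $\{\rho\leq a\}$, so \eqref{eq:cacc} and Lemma~\ref{lem:jensen} yield
$$
\int_{\{\rho<a\}}f^*\omega^n\leq L^2\int_a^bg(t)^2m(t)\,dt.
$$
If $g$ tends in $L^2(a,b)$ to the multiple of $1/m$ which has integral $1$, the last integral tends to $\bigl(\int_a^bdt/m\bigr)^{-1}$. Letting $b\to\infty$ we find that $f^*\omega^n=0$ on $\{\rho<a\}$, which is impossible since $f$ is nondegenerate.
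\end{proof}

\section{Surjectivity of injective maps of slow growth}\label{sect:surjective}

In this section we prove part 1 of Theorem~\ref{thm:main}. Once the omitted set is known to be pluripolar, a weaker growth condition is enough to show that it is empty.

\begin{prop}\label{prop:surjective}
Let $f:\C^n\to\C^n$ be an injective entire map such that $\C^n\setminus f(\C^n)$ is pluripolar. Suppose that there is $a>0$ with $(n-2)a<1$ such that
\begin{equation}\label{eq:weak growth}
\log M(r,f)\leq(\log r)^{1+a}
\end{equation}
for a sequence of radii $r\to\infty$. Then $f$ is surjective.
\end{prop}

Observe that for $n=2$ any exponent $a$ is allowed.

\begin{proof}[Proof of Theorem~\ref{thm:main}, part 1]
An injective holomorphic map $f:\C^n\to\C^n$ is biholomorphic onto an open set. In particular it is nondegenerate, and the set that it omits is pluripolar by Proposition~\ref{prop:omitted intro}. Let $a=n/(n-1)^2$, so that $(n-2)a=1-(n-1)^{-2}<1$. If \eqref{eq:weak growth} failed for all large $r$, we would have $\psi(r)^{n-1}>(\log r)^{n/(n-1)}$ for all large $r$, and $I_n(\psi)$ would be finite. Hence Proposition~\ref{prop:surjective} applies.
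\end{proof}

The rest of the section is devoted to Proposition~\ref{prop:surjective}. We set
$$
\Omega=f(\C^n),\qquad E=\C^n\setminus\Omega,\qquad v=\rho\circ f^{-1},\qquad\sigma=dd^cv.
$$
The function $v$ is a smooth exhaustion of $\Omega$, so it tends to $+\infty$ at every point of $E$, and $\sigma$ is a smooth closed positive form on $\Omega$. For a ball $U\subset\C^n$ let
$$
A(U,t)=\int_{U\cap\{v<t\}}\sigma\wedge\omega^{n-1}.
$$
The plan is to show that $A(U,t)$ stays bounded as $t\to\infty$ and that $\sigma$ extends across $E$ as a closed positive current. A potential of this current then shows that $E$ is empty.

Throughout, $T=\frac13\log r$, where $r$ is a large radius satisfying \eqref{eq:weak growth}, and constants do not depend on $T$ or $t$. We put $\beta=1-(n-2)a>0$. On $\{\rho\leq3T\}$ we have $0\leq\rho\circ f\leq CT^{1+a}$. Changing variables and using Lemma~\ref{lem:degree} we get, for $0\leq k\leq n$,
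\begin{equation}\label{eq:global mass}
\int_{\{v<T\}}\sigma^{n-k}\wedge\omega^k=\int_{\{\rho<T\}}\omega^{n-k}\wedge(f^*\omega)^k\leq CT^{ka}.
\end{equation}

\subsection{A length--area estimate}

Fix a smooth nonincreasing function $h$ with $h=1$ on $(-\infty,1]$ and $h=0$ on $[2,\infty)$, and let $\chi_t=h(v/t)$. The form $\chi_t\sigma$ has compact support in $\Omega$, and we extend it by zero to $\C^n$. The next lemma measures how far it is from being closed.

\begin{lem}\label{lem:length area}
Let $\eta$ be a smooth $(2n-3)$-form with compact support in a ball $U\subset\C^n$. There is a constant $C$ such that, for $0<t\leq T/2$,
$$
\left|\int\chi_t\,\sigma\wedge d\eta\right|\leq C\left(\frac{T^{1-\beta}}t\right)^{1/2}A(U,2t)^{1/2}.
$$
\end{lem}

\begin{proof}
By Stokes' theorem the left hand side equals $\left|\int d\chi_t\wedge\sigma\wedge\eta\right|$. Only the components of $\eta$ of bidegree $(n-2,n-1)$ and $(n-1,n-2)$ contribute. Each of them is a finite sum of forms $\theta\wedge\Gamma$, where $\theta$ is a smooth form of type $(0,1)$ or $(1,0)$ with compact support in $U$, and $\Gamma$ is a product of $n-2$ constant forms $i\alpha\wedge\bar\alpha$ with $\alpha$ of type $(1,0)$. The $(n-1,n-1)$-form $\sigma\wedge\Gamma$ is positive, so we may apply the Cauchy--Schwarz inequality to each term. On $U$, the forms $i\alpha\wedge\bar\alpha$ and $\pm i\theta\wedge\bar\theta$ are bounded by a multiple of $\omega$, and $d\chi_t=0$ outside $\{v<2t\}$. We obtain
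$$
\left|\int\chi_t\,\sigma\wedge d\eta\right|^2\leq C\,A(U,2t)\int_\Omega d\chi_t\wedge d^c\chi_t\wedge\sigma\wedge\omega^{n-2}.
$$
We pull back the last integral by $f$ and apply Lemma~\ref{lem:jensen} with $S=\omega\wedge(f^*\omega)^{n-2}$. By \eqref{eq:global mass} with $k=n-2$, it equals
$$
\int_t^{2t}\frac{h'(s/t)^2}{t^2}\left(\int_{\{\rho<s\}}\omega^2\wedge(f^*\omega)^{n-2}\right)ds\leq C\,\frac{T^{(n-2)a}}t=C\,\frac{T^{1-\beta}}t.\qedhere
$$
\end{proof}

\subsection{Exact forms which are positive near the omitted set}

We now use the topology of $\Omega$. Geometrically, a holomorphic disk with boundary in $\Omega$ can be closed up by a surface contained in $\Omega$, and the resulting $2$-cycle is a boundary in $\C^n$. The following lemma is a smoothed version of this remark.

\begin{lem}\label{lem:test form}
For every ball $U\subset\C^n$ there is a smooth $(2n-3)$-form $\eta$ with compact support in $\C^n$ such that $d\eta=\Theta-\gamma$, where
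\begin{enumerate}
\item $\gamma$ is a smooth form with compact support in $\Omega$;
\item $\Theta$ is a smooth $(n-1,n-1)$-form such that $\sigma\wedge\Theta\geq0$ on $\Omega$ and $\sigma\wedge\Theta\geq\sigma\wedge\omega^{n-1}$ on $U\cap\Omega$.
\end{enumerate}
\end{lem}

\begin{proof}
By compactness of $\overline U$, and since we can add such forms, it is enough to obtain the last inequality in a neighborhood of a given point $p\in\C^n$.

By Josefson's theorem there is a plurisubharmonic function $w\not\equiv-\infty$ on $\C^n$ with $w=-\infty$ on $E$. The set $\{w>-\infty\}$ is dense, so there are $n$ complex lines through $p$, with linearly independent directions, on none of which $w$ is identically $-\infty$. Each of them meets $E$ in a closed polar set, which has zero length.

Take one of these lines, and choose affine coordinates $(z',z_n)$ centered at $p$ in which it is $\{z'=0\}$. Some circle $\{z'=0,\ |z_n|=R\}$ is disjoint from $E$. Since $E$ is closed, there is $0<\epsilon<R$ such that the compact set
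$$
N=\left\{\|z'\|\leq\epsilon,\ R-\epsilon\leq|z_n|\leq R+\epsilon\right\}
$$
is contained in $\Omega$. Let $b(z_n)\geq0$ be smooth, equal to $1$ for $|z_n|\leq R-\epsilon$ and to $0$ for $|z_n|\geq R+\epsilon$. Let $c(z')\geq0$ be smooth and supported in $\{\|z'\|\leq\epsilon\}$, with $c(0)>0$. Define
$$
\Theta_0=b(z_n)\,c(z')\bigwedge_{j=1}^{n-1}i\,dz_j\wedge d\bar z_j.
$$
Then $d\Theta_0$ is a closed $(2n-1)$-form supported in $N$. Since $\Omega$ is diffeomorphic to $\R^{2n}$, we have $H_c^{2n-1}(\Omega)=0$. Thus $d\Theta_0=d\gamma_0$ for some smooth form $\gamma_0$ with compact support in $\Omega$. The form $\Theta_0-\gamma_0$ is closed and has compact support in $\C^n$. Since $H_c^{2n-2}(\C^n)=0$, it equals $d\eta_0$ for some smooth form $\eta_0$ with compact support.

For a semipositive $(1,1)$-form $s$, the product $s\wedge\Theta_0$ is nonnegative. Near $p$ it is comparable to the value of the Hermitian form $s$ on the direction of the chosen line, times the volume form. The sum of these values over $n$ independent directions is comparable to the trace of $s$. Hence a large multiple of the sum of the $n$ forms $\eta_0$ has the required properties near $p$.
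\end{proof}

\subsection{Extension of $\sigma$ and end of the proof}

\begin{lem}\label{lem:finite mass}
For every ball $U\subset\C^n$ we have $\int_{U\cap\Omega}\sigma\wedge\omega^{n-1}<\infty$.
\end{lem}

\begin{proof}
Fix an integer $N\geq1$ with $N\beta/2\geq(n-1)a$, and let $U_0=U$. For $0\leq j<N$, let $\eta_j,\Theta_j,\gamma_j$ be given by Lemma~\ref{lem:test form} for the ball $U_j$, and let $U_{j+1}$ be a ball containing the support of $\eta_j$. None of these objects depends on $T$.

Set $t_j=2^{j-N}T$ and $A_j=A(U_j,t_j)$. For $j<N$, Lemma~\ref{lem:test form} gives
$$
A_j\leq\int\chi_{t_j}\sigma\wedge\Theta_j=\int\chi_{t_j}\sigma\wedge\gamma_j+\int\chi_{t_j}\sigma\wedge d\eta_j.
$$
The first term on the right is bounded independently of $T$, because $\gamma_j$ has compact support in $\Omega$. We estimate the second by Lemma~\ref{lem:length area}, using $t_j\geq2^{-N}T$ and $\sqrt x\leq1+x$. This gives
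$$
A_j\leq C+CT^{-\beta/2}A_{j+1}^{1/2}\leq C'+C'T^{-\beta/2}A_{j+1}.
$$
By \eqref{eq:global mass} with $k=n-1$ we have $A_N\leq CT^{(n-1)a}$. Combining these inequalities we find
$$
A(U,2^{-N}T)=A_0\leq C\left(1+T^{-N\beta/2+(n-1)a}\right)\leq2C.
$$
The claim follows by letting $T\to\infty$ along our sequence.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:surjective}]
By Lemma~\ref{lem:finite mass}, the extension $\tilde\sigma$ of $\sigma$ by zero is a positive current on $\C^n$. It is closed. Indeed, for every test form $\eta$ of degree $2n-3$, dominated convergence together with Lemmas~\ref{lem:length area} and~\ref{lem:finite mass} gives
$$
\left|\langle\tilde\sigma,d\eta\rangle\right|=\lim_{T\to\infty}\left|\int\chi_{T/2}\,\sigma\wedge d\eta\right|\leq\lim_{T\to\infty}CT^{-\beta/2}=0.
$$
Hence $\tilde\sigma=dd^cu$ for some plurisubharmonic function $u$ on $\C^n$. The function $u-v$ is pluriharmonic on the simply connected domain $\Omega$, so $u-v=\Re g$ with $g$ holomorphic on $\Omega$.

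Suppose that there is a point $p\in E$. Since $u$ is locally bounded above and $v\to+\infty$ at every point of $E$, we have $\Re g\to-\infty$ at every point of $E$. For $k\geq1$, let $G_k=e^{g/k}$ on $\Omega$ and $G_k=0$ on $E$. This function is continuous on $\C^n$ and holomorphic outside its zero set, so it is entire by Rad\'o's theorem. As $G_1=G_k^k$ and $G_k(p)=0$, the function $G_1$ vanishes at $p$ to order at least $k$, for every $k$. Therefore $G_1\equiv0$, which contradicts $G_1=e^g$ on $\Omega$.
\end{proof}

\begin{rem}
Part 1 of Theorem~\ref{thm:main} can be stated without $\psi$: every Fatou--Bieberbach map satisfies
$$
\int^\infty\left(\frac{\log r}{\log M(r,f)}\right)^{n-1}\frac{dr}r<\infty.
$$
Indeed, $\mu(t)=\log M(e^t,f)$ is convex and $\mu(t)\geq t-O(1)$. So $\delta(t)=1+|\mu(0)|+(\mu(t)-\mu(0))/t$ is nondecreasing, bounds $\mu(t)/t$ for $t\geq1$, and is comparable to it for large $t$.
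\end{rem}

\section{Fatou--Bieberbach maps with prescribed growth}\label{sect:construction}

In this section we prove part 2 of Theorem~\ref{thm:main}. We use a quadratic automorphism whose inverse has degree
$$
D:=2^{n-1}.
$$
The growth of our map is governed by the degree $2$, while the escape of the omitted points is governed by the degree $D$. This accounts for the exponent $n-1$ in $I_n(\psi)$.

Let $P(z)=(z_2,\dots,z_n,z_1)$. Given a sequence $1\leq R_1\leq R_2\leq\cdots$ with $\sum1/R_k<\infty$, define
$$
g_k(z)=\left(z_2+\frac{z_1^2}{R_k},\ \dots,\ z_n+\frac{z_{n-1}^2}{R_k},\ z_1\right),\qquad f_k=g_1\circ\dots\circ g_k\circ P^{-k}.
$$
Each $g_k$ is a polynomial automorphism, since $z=g_k^{-1}(y)$ is given recursively by
\begin{equation}\label{eq:inverse}
z_1=y_n,\qquad z_{j+1}=y_j-z_j^2/R_k\quad(1\leq j<n).
\end{equation}

\subsection{Growth of the limit map}

\begin{lem}\label{lem:growth}
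A subsequence of $(f_l)$ converges locally uniformly to an injective entire map $f$ with Jacobian determinant $1$. If $r>0$ and $k\geq0$ satisfy $\sum_{j>k}1/R_j\leq1/(2r)$, then
$$
|f(z)|\leq(2r+1)^{2^k}\qquad\text{for }|z|\leq r.
$$
\end{lem}

\begin{proof}
We have $f_l=e_1\circ\dots\circ e_l$, where $e_j=P^{j-1}\circ g_j\circ P^{-j}$. Since $P$ preserves the maximum norm,
$$
|e_j(z)-z|\leq|z|^2/R_j.
$$
In particular $e_j$ is a polynomial automorphism tangent to the identity, so its Jacobian determinant is $1$. Moreover $|e_j(z)|\leq p_j(|z|)$, where $p_j(x)=x+x^2/R_j$ is increasing on $[0,\infty)$ and satisfies, for $x>0$,
$$
\frac1{p_j(x)}\geq\frac1x-\frac1{R_j},\qquad p_j(x)+1\leq(x+1)^2.
$$
Let $r,k$ be as in the statement, and let $l>k$ and $|z|\leq r$. The first inequality gives $|e_{k+1}\circ\dots\circ e_l(z)|\leq2r$. Applying the second one $k$ times gives $|f_l(z)|\leq(2r+1)^{2^k}$.

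For every $r$ there is such a $k$, so by Montel's theorem a subsequence converges to an entire map $f$, which satisfies the same bound. The map $f$ has Jacobian determinant $1$ and is a locally uniform limit of injective maps, so it is injective by Hurwitz's theorem.
\end{proof}

\subsection{An omitted open set}

\begin{lem}\label{lem:omits}
Suppose that $\sum_kD^{-k}\log R_k<\infty$. Then there is $s_0>0$ such that the map $f$ of Lemma~\ref{lem:growth} omits the open set
$$
W=\left\{y\in\C^n:\ |y_n|>\max\left(|y_1|,\dots,|y_{n-1}|,e^{s_0}\right)\right\}.
$$
\end{lem}

\begin{proof}
We first claim that, if $z=g_k^{-1}(y)$, then
\begin{equation}\label{eq:escape}
|y|=|y_n|\geq2R_k\quad\Longrightarrow\quad|z|=|z_n|\geq2R_k\left(\frac{|y|}{2R_k}\right)^D.
\end{equation}
Indeed, $|z_1|=|y|$. If $|z_j|\geq|y|$, then $|y_j|\leq|z_j|\leq|z_j|^2/(2R_k)$, and \eqref{eq:inverse} gives
$$
|z_{j+1}|\geq\frac{|z_j|^2}{2R_k}\geq|z_j|.
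$$
The claim follows after $n-1$ steps.

Now let $a_k=\log(2R_k)$ and, for $k\geq0$,
$$
s_k=(D-1)\sum_{j>k}D^{k-j}a_j.
$$
The series converges by hypothesis. It is a weighted average of the numbers $a_j$ with $j>k$, which are nondecreasing, so $s_k\geq a_{k+1}$. In particular $s_k\to\infty$. We also have
$$
s_k=Ds_{k-1}-(D-1)a_k.
$$
Let $W_k=\{y:\ |y|=|y_n|\geq e^{s_k}\}$. If $y\in W_{k-1}$, then $|y|\geq2R_k$, and by \eqref{eq:escape} the point $z=g_k^{-1}(y)$ satisfies $|z|=|z_n|$ and
$$
\log|z|\geq D\log|y|-(D-1)a_k\geq s_k.
$$
Thus $g_k^{-1}(W_{k-1})\subset W_k$. Since $W\subset W_0$, it follows that $|f_l^{-1}(y)|\geq e^{s_l}$ for every $y\in W$ and every $l$.

If $f(z)\in W$ for some $z$, then $f_l(z)\in W$ for infinitely many $l$, because $W$ is open. Hence $|z|\geq e^{s_l}$ for infinitely many $l$, which is impossible.
\end{proof}

\subsection{Choice of the parameters}

\begin{proof}[Proof of Theorem~\ref{thm:main}, part 2]
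Since $\delta$ is nondecreasing and $\int_1^\infty\delta^{1-n}<\infty$, we have $\delta(t)\to\infty$. For $k\geq1$ define
$$
t_k=\inf\left\{t\geq1:\ \delta(t)\geq2^{k+1}\right\},\qquad R_k=2^ke^{t_k}.
$$
The sequence $(t_k)$ is nondecreasing and tends to infinity, and $\sum1/R_k<\infty$. Let $f$ be given by Lemma~\ref{lem:growth}.

We first check that $f\in\EE_\psi$. Let $r=e^t$ be large, and choose $k\geq1$ with $t_k<t\leq t_{k+1}$. Then $\delta(t)\geq2^{k+1}$ and
$$
\sum_{j>k}\frac1{R_j}\leq2^{-k}e^{-t_{k+1}}\leq\frac1{2r}.
$$
By Lemma~\ref{lem:growth}, as soon as $\sqrt n\,(2r+1)\leq r^2$ we have
$$
\log M(r,f)\leq\log\sqrt n+2^k\log(2r+1)\leq2^{k+1}\log r\leq\psi(r)\log r.
$$

It remains to check the hypothesis of Lemma~\ref{lem:omits}. If $1\leq t<t_k$, then $\delta(t)<2^{k+1}$, that is, $D^{-k}<D\,\delta(t)^{1-n}$. Summing a geometric series of ratio $1/D\leq1/2$, we obtain
$$
\sum_{k\geq1}\frac{t_k-1}{D^k}=\int_1^\infty\sum_{k:\ t_k>t}D^{-k}\,dt\leq2D\int_1^\infty\delta(t)^{1-n}dt=2D\,I_n(\psi)<\infty.
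$$
Since $\log R_k=t_k+k\log2$, the series $\sum D^{-k}\log R_k$ converges. Hence $f$ omits a nonempty open set.
\end{proof}

The same results give the exact condition for the image to meet affine subspaces of any codimension $k\geq2$. Here $I_k(\psi)$ is defined like $I_n(\psi)$, with $k$ in place of $n$.

\begin{cor}
Let $2\leq k\leq n$ and let $\pi:\C^n\to\C^k$ be the projection onto the first $k$ coordinates. If $I_k(\psi)=\infty$, then the image of every nondegenerate $f\in\EE_\psi$ meets $\pi^{-1}(c)$ for all $c$ outside a pluripolar subset of $\C^k$. If $I_k(\psi)<\infty$, then $\EE_\psi$ contains a Fatou--Bieberbach map whose image misses $\pi^{-1}(c)$ for all $c$ in a nonempty open set.
\end{cor}

\begin{proof}
For the first statement, take an affine $k$-plane through a noncritical point of $f$ on which $\pi\circ f$ is nondegenerate. In isometric affine coordinates on this plane, $\pi\circ f$ belongs to the class defined by the function $2\psi(2r)$, whose integral $I_k$ also diverges. So Proposition~\ref{prop:omitted intro} applies in dimension $k$. For the second statement, apply Theorem~\ref{thm:main} in dimension $k$ to $\max(1,\psi/2)$, and take the product of the resulting map with the identity of $\C^{n-k}$.
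\end{proof}

\end{document}
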